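\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newcommand{\proj}{\mathbf P}
\newcommand{\oh}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\begin{document}
\title{A Note On $p$-adic Quantum Cohomology And The Numbers Of Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\pagestyle{plain}

\section{Summary}
Let $N_{g,d}$ count the irreducible plane curves of degree $d$ and genus $g$
through $3d-1+g$ general points, and let $N_d=N_{0,d}$. By [P], there are
$\binom{d-1}{2}N_d$ elliptic curves of degree $d$ with a fixed general
$j$-invariant through $3d-1$ general points, and the automorphisms of the
curve $j=0$ force $3\mid N_d$ whenever $3\mid d$. Gr\"unberg and Moree
[G-M, \S5.1] tabulated $N_d$ modulo other primes. They observed, without
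proof, that almost all $N_d$ are divisible by $5$, $11$, $17$, $23$ and $29$.

Here the numbers $N_{g,d}$ are studied in every genus, modulo all powers of
every prime $p\geq5$. The curve $j=0$ again governs the answer. Let $v$ be the
$p$-adic valuation, and let $p+1-a_p$ be the number of $\mathbb F_p$-points of
the Fermat cubic.

\begin{thm}\label{plane}
Let $p\geq 5$ and $g\geq0$.
\begin{enumerate}
\item[(i.)] Let $p\equiv1 \bmod 3$. There is a constant $e=e(g,p)$, equal to
$0$ if $p>3g$, such that
$$\forall r\geq1,\ \forall d\geq \tfrac23pr,\qquad
N_{g,\,d+p^r(p-1)/3}\ \equiv\ a_p^{3p^r}N_{g,d} \mod p^{r-e}.$$
\item[(ii.)] Let $p\equiv 2\bmod 3$. Then
$$v(N_{g,d})\ \geq\ \frac{3d}{(p-1)(2p-1)}-O(\log d).$$
\item[(iii.)] Let $p\equiv 2\bmod 3$. The equality
$$\liminf_{d\to\infty}\frac{v(N_d)}{d}=\frac{3}{(p-1)(2p-1)}$$
holds if and only if $p\nmid N_{(p+1)/3}^2+972\,N_{(2p+2)/3}$.
\end{enumerate}
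\end{thm}

By the values in [D-I], the condition in (iii.) holds for $p=5,11,17$. For
example, $\liminf v_5(N_d)/d=1/12$. The exact rate is not determined here in
positive genus or when the condition fails, and $p=2$ is not treated.

Theorem \ref{plane} comes from a general property of quantum cohomology.
Gromov--Witten potentials are exponential generating series, so their evident
$p$-adic radius of convergence is only $p^{-1/(p-1)}$. It will be shown that
they behave much better in canonical coordinates.

Let $X$ be a Fano manifold and $H=H^*(X)$. Fix a value
$q:H_2(X,\Z)\to\overline\Q^{\,*}$ of the quantum parameters. {\em Assume that
small quantum multiplication by $c_1(X)$ has distinct eigenvalues
$u_1,\ldots,u_\rho$ on $H$.} This holds for general $q$ if the small quantum
ring is semisimple and generated by divisors, for instance for toric Fano
manifolds and complete flag manifolds. Let
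$$F_g(t)=\sum_{n,\beta}\frac{q^\beta}{n!}\,
\langle t,\ldots,t\rangle_{g,n,\beta},\qquad t\in H .$$
A {\em correlator} is a derivative
$\partial_{\gamma_1}\cdots\partial_{\gamma_n}F_g$ along integral classes, with
$n\geq1$ and $2g-2+n>0$. The eigenvalues of multiplication by the Euler field
at $t$ are the canonical coordinates $u_i+s_i(t)$. The flat coordinates $t$ and
the correlators are power series in $s=(s_1,\ldots,s_\rho)$. Fix an embedding
$\overline\Q\subset\overline\Q_p$ for each $p$.

\begin{thm}\label{integral}
The following hold for all but finitely many $p$.
\begin{enumerate}
\item[(i.)] In the flat coordinates and in the genus $0$ correlators, the
coefficient of $s_1^{n_1}\cdots s_\rho^{n_\rho}$ has valuation at least
$-\sum\fl{n_i/p}$. Every correlator of every genus satisfies the same bound up
to an additive constant.
\item[(ii.)] Let $\gamma\in H^*(X,\Z)$ and
$b_n=\sum_\beta q^\beta\langle\gamma,\ldots,\gamma\rangle_{g,n,\beta}$. There
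are positive integers $m$ and $C$ such that
$$\forall r\geq1,\ \forall n\geq Cr,\qquad v(b_{n+mp^r}-b_n)\geq r .$$
\end{enumerate}
\end{thm}

\begin{thm}\label{mero}
Let $X$ be toric. For all but finitely many $p$, the flat coordinates and the
correlators of all genera are quotients of power series which converge on the
whole open polydisc $|s_i|_p<1$. For $\proj^2$ and $q=1$, this holds for all
$p\geq5$.
\end{thm}

Theorem \ref{mero} is a $p$-adic Painlev\'e property. It is a nonlinear
analogue of Dwork's theorem that solutions of Picard--Fuchs equations converge
on unit discs.

The closest earlier results concern the small quantum connection, which is
linear: its $p$-curvature [Ch], its $p$-adic splittings [Se], and its Frobenius
structures [B-P-S]. Denominators of isomonodromic solutions are related to
algebraicity in [L-L]. The model for Theorem \ref{plane} is the work of Carlitz
[Ca] and Katz [Ka] on Taylor coefficients of elliptic functions, and the passage
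from derivations to congruences follows their ideas. Solving a Birkhoff
factorization by an infinite determinant is standard [Sg-W]. It was done
$p$-adically for soliton equations by Anderson [An].

\section{The Birkhoff Factorization}
\subsection{Canonical Coordinates}\label{can}
Let $K$ be a finite unramified extension of $\Q_p$, enlarged when necessary,
with ring of integers $W$ and residue field $\mathbb F$. Only primes with the
following properties are considered: $p\geq 5$, $H^*(X,\Z)$ has no $p$-torsion,
the $u_i$ lie in $W$, and the values of $q$ and the differences $u_i-u_j$ lie
in $W^*$. This excludes finitely many primes. For $\proj^2$ and $q=1$, it
excludes only $2$ and $3$.

Let $U=c_1(X)*$ be small quantum multiplication, and let $\one\in H$ be the
unit. The hypothesis on $U$ forces the odd cohomology to vanish. The small
quantum product of a Fano manifold is integral, so its idempotents lie in
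$H_W=H^*(X,W)$. Normalizing them yields an orthonormal basis
$f_1,\ldots,f_\rho$ of $H_W$ with $(f_i,\one)\in W^*$. Matrices are written in
this basis, and $s$ also denotes the diagonal matrix with entries $s_i$. Let
$\mu$ act on $H^{2k}$ by $k-\frac12\dim X$, and let
$$\nabla=z^2\partial_z+z\mu+U .$$
Two standard results are required ([Du], [G2], [T]).
\begin{enumerate}
\item[(a.)] There is a matrix $R(t,z)=\sum_{k\geq0}R_k(t)z^k$ over $K[[t,z]]$
with
$$z\partial_\gamma(Re^{s/z})=\gamma*_t(Re^{s/z}),\qquad R(t,-z)^TR(t,z)=1 .$$
The columns of $R_0(t)$ are the normalized idempotents $f_i(t)$. The $i^{th}$
column of $R(0,z)$ is the unique solution of $\nabla\xi=u_i\xi$ with constant
term $f_i$.
\item[(b.)] (Givental--Teleman) Each correlator is a finite sum over stable
graphs. The sum is a polynomial in the entries of the $R_k(t)$ and in the
$(f_i(t),\one)^{-1}$. Its coefficients lie in $W$, apart from $\psi$-integrals
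on moduli spaces of curves and inverse orders of automorphism groups of
graphs. In genus $0$,
$$\partial_{\gamma_1}\partial_{\gamma_2}\partial_{\gamma_3}F_0=
\sum_i\frac{(f_i(t),\gamma_1)(f_i(t),\gamma_2)(f_i(t),\gamma_3)}{(f_i(t),\one)},
\qquad \partial_\gamma s_i=\frac{(f_i(t),\gamma)}{(f_i(t),\one)} .$$
\end{enumerate}
Let $P_i(z)$ be the projection onto the $i^{th}$ column of $R(0,z)$ along the
other columns.

\subsection{The Linear Equations}
Let $D(z)$ be an invertible diagonal matrix over $K[[z]]$. Write
$$M=R(0,z)D=\sum_{a\geq 0} M_az^a,\qquad M^{-1}=\sum_{a\geq0}M'_az^a,$$
$$Y=R(t,z)\,D\,e^{s/z}=\sum_{k\in\Z}Y_kz^k .$$
The $Y_k$ are power series in $s$. For $j,k,l\geq0$, define
$$T_{jl}=\frac{(-1)^j\,s^{j+l+1}}{j!\,l!\,(j+l+1)},\qquad
V_{lk}=\sum_{a=0}^{l}M'_a\,M_{k+l+1-a}.$$

\begin{lm}\label{lin}
For all $k\geq0$,
\begin{equation}\label{Y}
Y_k=M_k+\sum_{j,l\geq0}Y_jT_{jl}V_{lk}.
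\end{equation}
Moreover,
\begin{equation}\label{tR}
t=\sum_{j,l\geq0}Y_jT_{jl}M'_l\,\one,\qquad
(RD)_k=\sum_{j\geq0}Y_{k+j}\frac{(-s)^j}{j!}.
\end{equation}
\end{lm}
\begin{proof}
Let the subscripts $+$ and $-$ denote the parts of non-negative and negative
degree in $z$. Since $Ye^{-s/z}=RD$ has no negative part,
$RD=[Y_+e^{-s/z}]_+$. This is the second formula of (\ref{tR}). Hence
$$Y_-=\big[[Y_+e^{-s/z}]_+\,e^{s/z}\big]_- .$$
The identity $\sum_{i\leq j}(-1)^i\binom ni=(-1)^j\binom{n-1}j$ with
$n=j+l+1$ turns this equation into
$$Y_{-l-1}=\sum_{j\geq0}Y_jT_{jl}.$$

Let $S=YM^{-1}$. By (a.), $z\partial_\gamma S=\gamma*_tS$, and $S=1$ at $t=0$.
Therefore $S=1+S_1z^{-1}+\cdots$ with $S_1\one=t$. Since $Y_+M^{-1}$ has no
negative part, $S=1+[Y_-M^{-1}]_-$. The coefficient of $z^{-1}$ gives the
formula for $t$. The coefficient of $z^k$ in $Y=SM$ gives (\ref{Y}).
\end{proof}
\noindent
As $T_{jl}$ has order $j+l+1$ in $s$, iteration of (\ref{Y}) determines the
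$Y_k$.

\section{An Integrality Result}
Let $y_i=s_i^p/p$, and let $\oh\subset K[[s]]$ be the image of $W[[s,y]]$. The
ring $\oh$ consists of the series which satisfy the bound of Theorem
\ref{integral}(i.). It is $s$-adically closed and stable under the
$\partial/\partial s_i$. An element of $\oh$ with unit constant term is a unit.
Let
$$\kappa(n)=v\big(\fl{n/p}!\big)=v(n!)-\fl{n/p},\qquad \ell(n)=\kappa(2n+1).$$
The function $\kappa$ is non-decreasing and superadditive, and
$p^{\kappa(n)}s_i^n/n!\in\oh$. The valuation of a matrix is the least valuation
of its entries.

\begin{lm}\label{crit}
Suppose $M$ and $M^{-1}$ are defined over $W[[z]]$, and
\begin{equation}\label{star}
\forall a,b\geq0,\qquad v(M'_a)+v(M_b)\geq\ell(a+b).
\end{equation}
Then the entries of $t$ and of the $(RD)_k$ lie in $\oh$, and Theorem
\ref{integral}(i.) holds for $p$.
\end{lm}
\begin{proof}
By (\ref{star}), $M_k$ and $M'_k$ are divisible by $p^{\ell(k)}$, and $V_{lk}$
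is divisible by $p^{\ell(l)+\ell(k)}$. The matrix $T_{jl}$ is an integer
multiple of $s^n/n!$ with $n=j+l+1$. Since $\max(2j+1,2l+1)\geq n$, the matrix
$p^{\ell(j)+\ell(l)}T_{jl}$ has entries in $\oh$. Iteration of (\ref{Y}) now
shows $Y_k$ has entries in $p^{\ell(k)}\oh$. All terms in (\ref{tR}) therefore
have entries in $\oh$.

Since $D(0)=M_0$ is invertible over $W$, the $f_i(t)$ are defined over $\oh$,
and the $(f_i(t),\one)$ are units. Each $R_k(t)$ is defined over $\oh[1/p]$.
By (b.), the derivations $\partial_\gamma$ preserve $\oh$, the genus $0$
correlators lie in $\oh$, and all correlators lie in $\oh[1/p]$.
\end{proof}

\begin{lm}\label{fano}
If $p>16\rho$, then $D$ can be chosen so that Lemma \ref{crit} applies.
\end{lm}
\begin{proof}
Let $Q(x)=\prod_i(x-u_i)^p$. The first step is the congruence
\begin{equation}\label{nil}
Q(\nabla)\equiv0 \mod p\qquad\text{on } H_W[z].
\end{equation}
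It is a special case of a result of Chen [Ch], and a proof is included.

The quantum Steenrod operations of [Se-W, \S1] are used, with the odd
equivariant parameter set to $0$ and the even one to $-z$. They assign to each
$\alpha\in H^*(X,\mathbb F)$ an endomorphism $\Sigma_\alpha$ of
$H^*(X,\mathbb F)[z]$. It is polynomial in $z$ since $X$ is Fano. The map
$\alpha\mapsto\Sigma_\alpha$ is a Frobenius-linear ring homomorphism for the
quantum product, and $\Sigma_\alpha=\alpha^{*p}*$ at $z=0$. Before $q$ is
specialized, the operation of a homogeneous class has degree divisible by $p$
and commutes with the quantum connection. Hence $\Sigma_\alpha$ commutes with
$\nabla$. The images of the idempotents therefore split $H^*(X,\mathbb F)[z]$
into $\nabla$-stable summands of rank one.

The operator $\nabla^p$ is $\mathbb F[z]$-linear, since $(z^2\partial_z)^p=0$.
Its matrix has degree at most $p$, and the coefficient of $z^p$ is
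$\mu^p-\mu=0$. So $\nabla^p$ acts on the $i^{th}$ summand by a polynomial of
degree less than $p$. This polynomial has derivative $0$, because $\nabla^p$
commutes with $\nabla$. It is thus the constant $u_i^p$, and (\ref{nil})
follows.

The second step lifts the splitting to characteristic $0$. Let
$\delta=\rho p=\deg Q$. By the Chinese remainder theorem, the $Q$-adic
completion of $W[x]$ contains an idempotent
$$\varepsilon_i=\sum_{k\geq0}c_k(x)Q(x)^k,\qquad\deg c_k<\delta,$$
which is $1$ modulo all powers of $x-u_i$, and $0$ modulo all powers of $x-u_j$
for $j\neq i$. On multiples of the $j^{th}$ column of $R(0,z)$, $\nabla$ acts
by $u_j+z^2\partial_z$. Hence $P_i=\varepsilon_i(\nabla)$ modulo every power of
$z$. Apply this formula to a vector of $H_W$. The $k^{th}$ term is divisible by
$p^k$ by (\ref{nil}), and has degree less than $(k+1)\delta$ in $z$. Therefore
the coefficient of $z^a$ in $P_i$ has valuation at least $\fl{a/\delta}$.

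Modulo $p$, $P_i$ is a rank one idempotent over $\mathbb F[z]$ of degree less
than $\delta$. So there are a column $\xi_i$ and a row $\eta_i$ over $W[z]$, of
degrees less than $\delta$, with $P_i\equiv\xi_i\eta_i$ and
$\eta_i\xi_i\equiv1$. Let $M$ have columns $P_i\xi_i$. Then $M^{-1}$ has rows
$\eta_iP_i/(\eta_iP_i\xi_i)$. The coefficient of $z^a$ in $\eta_iP_i\xi_i-1$
has valuation at least $\max(1,a/\delta-3)\geq a/(4\delta)$. The bound
$a/(4\delta)$ passes to $(\eta_iP_i\xi_i)^{-1}$. Hence $M_a$ and $M'_a$ are
integral, with valuations at least $(a-2\delta)/(4\delta)$.

Let $n=a+b$. If $2n+1<p^2$, then $\ell(n)=0$. Otherwise $n\geq8\delta$, and
$$\ell(n)\leq\frac{2n}{p(p-1)}\leq\frac n{8\delta}\leq\frac n{4\delta}-1
\leq v(M'_a)+v(M_b).$$
This is (\ref{star}).
\end{proof}

Theorem \ref{integral}(i.) is proven. Part (ii.) follows from the next Lemma,
applied to $\partial=\partial_\gamma$ and a multiple $f$ of
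$\partial_\gamma^3F_g$.

\begin{lm}\label{kummer}
Let $\partial=\sum h_i\,\partial/\partial s_i$ with $h_i\in\oh$. There are $m$
and $C$ such that $(\partial^{n+mp^r}f-\partial^nf)(0)\in p^rW$ for all
$f\in\oh$, $r\geq1$ and $n\geq Cr$.
\end{lm}
\begin{proof}
Lift $\partial$ to a derivation of $W[[s,y]]$, using
$\partial_{s_i}+s_i^{p-1}\partial_{y_i}$ for $\partial/\partial s_i$. Let
$J=(s,y)$. Modulo $p$, the powers $\partial^{p^j}$ are derivations. Since
$\mathbb F$ is finite, two of them agree on the variables modulo $J^2$. Their
difference has the form
$$\Theta=\partial^{p^j}(\partial^{m_0}-1)=\eta+p\,\Xi .$$
Here $\eta$ is a derivation with $\eta(J)\subset J^2$, and
$\Xi(J^i)\subset J^{i-n_0}$ for $n_0=p^j+m_0$. Give the variables weight $1$
and $p$ weight $n_0+1$. Then $\Theta$ raises weights. Hence
$v(\Theta^if(0))\geq i/(n_0+1)$ for all $f$.

Let $n\geq p^j(n_0+1)r$, and expand
$$\partial^n(\partial^{m_0p^r}-1)=
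\sum_{i\geq1}\binom{p^r}{i}\,\partial^n(\partial^{m_0}-1)^i .$$
Apply both sides to $f$ and evaluate at $0$. A term with $i\geq(n_0+1)r$ has
valuation at least $r$. Any other term has valuation at least
$r-v(i)+i/(n_0+1)\geq r-C_0$, for an integer $C_0$ independent of $r$ and $i$.
Replace $r$ by $r+C_0$, and let $m=m_0p^{C_0}$.
\end{proof}

\section{A Continuation Result}
In this section and the next, $D=1$ and $M=R(0,z)$.

\begin{lm}\label{toric}
Let $X$ be toric. For all but finitely many $p$,
\begin{equation}\label{gauss}
v(M_a)=v(M'_a)\geq\frac a{p-1}-O(\log (a+2)).
\end{equation}
For $\proj^2$, $q=1$ and all $p\geq5$, both (\ref{gauss}) and the hypotheses of
Lemma \ref{crit} hold.
\end{lm}
\begin{proof}
The equality follows from $M^{-1}(z)=M(-z)^T$. The toric mirror theorem ([G1],
[I]) provides a Laurent polynomial $\mathcal W$ with nondegenerate critical
points and critical values $u_i$. It also assigns to each $\gamma\in H$ a
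Laurent polynomial $A_\gamma$, depending polynomially on $z$. Up to a factor
independent of $\gamma$ and $z$, the pairing of $\gamma$ with the $i^{th}$
column of $M$ is the stationary phase expansion of
$$z^{-\dim X/2}\int A_\gamma\,e^{(\mathcal W-u_i)/z}\,\frac{dx}x$$
at the $i^{th}$ critical point.

For almost all $p$, the critical points are $W$-points of the torus with unit
Hessian. By the formal Morse lemma over $W$, there are coordinates in which
$\mathcal W-u_i=-\frac12\sum\xi_j^2$. The rest of the integrand is a series in
$\xi$ with bounded coefficients. The Gaussian average of $\prod\xi_j^{2k_j}$ is
$\prod(2k_j-1)!!\,z^{k_j}$, and
$$v\big((2k-1)!!\big)=v((2k)!)-v(k!)\geq\frac k{p-1}-O(\log (k+2)).$$
This proves (\ref{gauss}).

For $\proj^2$, $\mathcal W=x_1+x_2+1/(x_1x_2)$. The powers $\one,h,h^2$ of the
hyperplane class have $A_\gamma=1,x_1,x_1x_2$. The Hessians are $3$ times roots
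of unity, so the argument applies for all $p\geq5$. The normalizing factor is a
unit, since the leading terms on both sides are primitive vectors. Now
$v((2k-1)!!)\geq(k-\frac{p-1}2)/p$. Hence $v(M_a)\geq(a-p+1)/p$, which means
$v(M_a)\geq\fl{a/p}$.

Let $n=a+b$ and $i=\fl{n/p}$. If $\ell(n)>0$, then $i\geq2$ and
$$\ell(n)\leq v((2i+1)!)\leq i/2\leq i-1\leq\fl{a/p}+\fl{b/p}.$$
This is (\ref{star}).
\end{proof}

\begin{lm}\label{fred}
Assume (\ref{gauss}). There is a series $\tau(s)$ with $\tau(0)=1$ such that
$\tau$, $\tau t$ and all $\tau R_k$ converge for $|s_i|_p<1$.
\end{lm}
\begin{proof}
Choose $\pi\in\overline K$ with $v(\pi)=\epsilon>0$. Work in the Tate algebra
of the polydisc $v(s_i)\geq2\epsilon$. Let $Z$ and $Z^0$ be the rows with
blocks $\pi^kY_k/k!$ and $\pi^kM_k/k!$. Equation (\ref{Y}) reads
$Z(1-\mathcal K)=Z^0$, where
$$\mathcal K_{jk}=\pi^{k-j}\sum_l\,(j!\,l!\,T_{jl})\,\frac{V_{lk}}{l!\,k!}.$$
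The first factor in the sum has valuation at least
$2\epsilon(j+l+1)-\log_p(j+l+1)$. By (\ref{gauss}), the second has valuation at
least $-O(\log(k+l+2))$. Hence
$$v(\mathcal K_{jk})\geq\epsilon(j+k)-O(\log(j+k+2)).$$
The entries of $\mathcal K$ tend to $0$. So the determinant
$\tau=\det(1-\mathcal K)$ and the adjugate of $1-\mathcal K$ exist as limits of
finite truncations, and the adjugate is bounded ([Sr], [Co]). The series $\tau$
does not depend upon $\pi$.

The entries of $Z^0$ tend to $0$ by (\ref{gauss}). By uniqueness of the formal
solution of (\ref{Y}), $\tau Z$ is the product of $Z^0$ and the adjugate.
Therefore $v(\tau Y_k/k!)\geq-\epsilon k-O(1)$. After multiplication by $\tau$,
both series in (\ref{tR}) converge in the Tate algebra. Finally, let
$\epsilon\to0$.
\end{proof}
\noindent
Theorem \ref{mero} follows from Lemmas \ref{toric} and \ref{fred} and from (b.).

\section{The Numbers $N_{g,d}$}
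\subsection{A Line in Canonical Coordinates}
Let $X=\proj^2$, $q=1$, $p\geq5$ and $t=t_0\one+t_1h+t_2h^2$. The Euler field
is $E=t_0\one+3h-t_2h^2$, and $u_i=3\lambda_i$, where the $\lambda_i$ are the
cube roots of unity. The point invariants of $\proj^2$ are the numbers
$N_{g,d}$ (see [V]). Let
$$\Phi_g(x)=\sum_{d\geq1}N_{g,d}\frac{x^{3d-1+g}}{(3d-1+g)!},\qquad
x=t_2\,e^{t_1/3}.$$
By the divisor equation,
\begin{equation}\label{phi}
\Phi_g'''(x)=e^{(g-4)t_1/3}\,\partial_{t_2}^3F_g .
\end{equation}

Restrict all series to the line $s_i=\lambda_i^2s$. From now on, $s$ is a
single variable, $y=s^p/p$, and $\oh$ consists of the series
$$\sum_{0\leq a<p,\ b\geq0}c_{ab}\,s^ay^b,\qquad c_{ab}\in W .$$
By Lemmas \ref{crit} and \ref{toric}, $t_1$, $t_2$ and the entries of all $R_k$
lie in $\oh$. By (b.), there is an integer $e=e(g,p)\geq0$ with
\begin{equation}\label{Fg}
p^e\,\partial_{t_2}^3F_g\in\oh .
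\end{equation}
If $p>3g$, one may take $e=0$. Indeed, the graphs have at most $3g$ edges and
auxiliary legs in total, so their automorphism groups have order prime to $p$.
The $\psi$-integrals are $p$-integral, because no stable pointed curve of genus
at most $g$ has an automorphism of prime order $p>2g+1$.

The eigenvalues of $h^2*$ are the $\lambda_i^2$, so $t_2=s+O(s^2)$. Let $\zeta$
be a cube root of unity. By homogeneity, the substitution
$(t_0,t_1,t_2)\mapsto(\zeta t_0,t_1,\zeta^{-1}t_2)$ multiplies the spectrum of
$E*$ by $\zeta$. It preserves the line and sends $s$ to $\zeta^{-1}s$. Hence
\begin{equation}\label{sym}
t_1\in s^3K[[s^3]],\qquad t_2\in s+s^4K[[s^3]].
\end{equation}
In particular, the monomial $y$ can occur in $t_2$ only if $p\equiv1\bmod3$.
This separates the two cases of Theorem \ref{plane}.

\subsection{The Primes $p\equiv2 \bmod 3$}
Let $c\in W$ be the coefficient of $y^2$ in $t_2$. Let $\sigma=2/(2p-1)$.

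\begin{lm}\label{ss}
Let $n=3d-4+g\geq0$. Then $v(N_{g,d})\geq v(n!)-n\sigma-e$. The radius of
convergence of $\Phi_0$ equals $p^{-\sigma}$ if $c$ is a unit, and is larger
otherwise.
\end{lm}
\begin{proof}
Let $\pi^{2p-1}=p$ and $s=\pi^2\xi$. Then $s^ay^b=\pi^{2a+b}\xi^{a+pb}$. By
(\ref{sym}), $2a+b$ is a positive multiple of $3$ for the monomials of $t_1$,
and is $2$ modulo $3$ for those of $t_2$. Since $v(\pi^3)>1/(p-1)$, the series
$e^{t_1/3}$ converges on a disc slightly larger than $|\xi|\leq1$, and is
congruent to $1$ modulo $\pi^3$. Hence $x/\pi^2$ is an integral series in
$\xi$, convergent on such a disc, and
\begin{equation}\label{red}
x/\pi^2\ \equiv\ \xi+c\,\xi^{2p} \mod\pi^3 .
\end{equation}
The inverse series expresses $\xi$ integrally in terms of $x/\pi^2$. By
(\ref{phi}) and (\ref{Fg}), $p^e\Phi_g'''$ is an integral series in $x/\pi^2$.
This is the inequality.

If $p\mid c$, the linear term of $x(s)$ strictly dominates the others on a
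slightly larger disc. Then $x(s)$ is invertible on that disc, and $\Phi_0$
converges there.

Let $c$ be a unit. Let $A(x)$ and $B(x)$ be the traces of the square and the
cube of the traceless part of $E*$ at the point $xh^2$. They are polynomials
over $\Z[\frac13]$ in $x,\Phi_0,\Phi_0',\Phi_0'',\Phi_0'''$. The spectrum of
$E*$ at $t$ is obtained from the spectrum at $xh^2$ by multiplying by
$e^{t_1/3}$ and adding $t_0$. On the line, it consists of the
$3\lambda_i+\lambda_i^2s$. Therefore
\begin{equation}\label{AB}
e^{2t_1/3}A(x)=18s,\qquad e^{t_1}B(x)=81+3s^3 .
\end{equation}
Suppose $\Phi_0$ converges on the closed disc $|x/\pi^2|\leq1$. Then
$\pi^{-6}A^3/B^2$ is meromorphic on this disc. Pass to residue fields of the
Gauss norms. By (\ref{red}) and (\ref{AB}), $\xi^3$ is then a rational function
of $\xi+c\,\xi^{2p}$ over $\overline{\mathbb F}$. The degrees make this
impossible.
\end{proof}

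Since $v(n!)=n/(p-1)-O(\log n)$ and
$$\frac1{p-1}-\sigma=\frac1{(p-1)(2p-1)},$$
Theorem \ref{plane}(ii.) is proven. Part (iii.) requires the value of $c$.

\begin{lm}
$-3^7c\equiv N_{(p+1)/3}^2+972\,N_{(2p+2)/3}\mod p$.
\end{lm}
\begin{proof}
View $s$ as a series in $x$. By (\ref{red}), the coefficient of $x^{2p}$ in
$p^2s$ is $-c$ modulo $p$. Hence $s^{(2p)}(0)\equiv-2c$.

Write $\Phi=\Phi_0$. Equations (\ref{AB}) give
$$s\,(1+s^3/27)^{-2/3}=\frac A{18}\Big(\frac B{81}\Big)^{-2/3}.$$
So $s=G(x,\Phi,\Phi',\Phi''-1,\Phi''')$ for a power series $G$ over $\Z_p$. If
the explicit variable $x$ is set to $0$, then $E*=3h*$, and $h*$ has
characteristic polynomial
$$\lambda^3-\tfrac1{27}\Phi\,\lambda^2-\tfrac89\Phi'\lambda-\Phi''.$$
In that case $A=\frac2{243}\Phi^2+16\Phi'$.

Consider the ring of series $\sum b_nx^n/n!$ with $b_n\in\Z_p$. Modulo $p$, the
operator $\mathcal D=(d/dx)^p$ is a derivation of this ring, and
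$\mathcal Dx=0$. At the origin,
$$\mathcal D\Phi=N_{(p+1)/3},\qquad \mathcal D\Phi'=\mathcal D\Phi''=0,\qquad
\mathcal D^2\Phi'=N_{(2p+2)/3}.$$
The chain rule yields
$$-2c\equiv\mathcal D^2s(0)\equiv
\frac1{18}\Big(\frac4{243}N_{(p+1)/3}^2+16\,N_{(2p+2)/3}\Big).$$
The Lemma follows.
\end{proof}

\subsection{The Primes $p\equiv1\bmod3$}
Now $p=6k+1\geq7$. Let $c\in W$ be the coefficient of $y$ in $t_2$.

\begin{lm}\label{hasse}
$c\equiv a_p^3\not\equiv0\mod p$.
\end{lm}
\begin{proof}
Consider the coefficient of $s^p$ in the formula (\ref{tR}) for $t$. The only
terms which can be non-integral are the $M_jT_{jl}M'_l\one$ with $j+l=p-1$.
Since $(-1)^jj!\,l!\equiv-1$ and $t_2=(t,\one)$,
$$c\equiv-[z^{p-1}]\sum_i\lambda_i^{2p}(P_i\one,\one).$$
Modulo $p$, $\nabla^p$ is $\mathbb F[[z]]$-linear and acts on the columns of
$M$ by the $u_i^p$. So $\sum\lambda_i^{2p}P_i=\frac19\nabla^{2p}$.

Let $w=z^{-3}$ and $\theta=w\partial_w$. Let $L(w)$ be the matrix of $h*$ with
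quantum parameter $w$, in the basis $\one,h,h^2$. Then
$z^\mu\nabla z^{-\mu}=3z(L-\theta)$. The $p^{th}$ power of this operator is
$3z^p\Psi$, where
$$\Psi=(L-\theta)^p-(L-\theta).$$
Hence $\frac19(\nabla^{2p}\one,\one)=z^{2p-2}(\Psi^2\one,\one)$, and
$c\equiv-[w^{2k}](\Psi^2\one,\one)$.

The operator $\Psi$ is a matrix over $\mathbb F_p[w]$ which commutes with
$L-\theta$, and $\Psi(0)=-L(0)$. As $L(0)$ is nilpotent, a matrix commuting
with $L-\theta$ is determined modulo $w^p$ by its constant term. Let
$\varphi_\pm=\sum(\pm w)^n/n!^3$, so $\theta^3\varphi_\pm=\pm w\varphi_\pm$.
The matrix
$$(\theta^2\varphi_+,\ \theta\varphi_+,\ \varphi_+)^T\,
(\varphi_-,\ -\theta\varphi_-,\ \theta^2\varphi_-)$$
commutes with $L-\theta$ and has constant term $L(0)^2$. It therefore equals
$\Psi^2$ modulo $w^p$. By Dixon's identity
$\sum_a(-1)^a\binom{2k}a^3=(-1)^k(3k)!/k!^3$,
$$c\equiv-[w^{2k}]\,\varphi_+\varphi_-=-\frac{(-1)^k(3k)!}{k!^3\,(2k)!^3}.$$

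The congruence $\binom{3k}k\equiv\binom{-1/2}k$ gives
$(3k)!\,k!\equiv(-4)^{-k}(2k)!^2$. Cube it, and use $4^{3k}\equiv1$ and
$(3k)!^4\equiv1$. The result is $c\equiv-(2k)!^{-9}$. On the other hand, $a_p$
is congruent to the Hasse invariant of the Fermat cubic, which is
$(p-1)!/(2k)!^3\equiv-(2k)!^{-3}$.
\end{proof}

Choose $\omega\in W$ with $\omega^{p-1}=c$. Let
$$Q=e^{\omega x}-1,\qquad \epsilon=\frac1{3(p-1)}.$$

\begin{lm}\label{mult}
$p^e\Phi_g'''=\sum_{i\geq0}G_iQ^i$ with $G_i\in K$ and
$v(G_i)\geq-(1+\epsilon)\fl{i/p}$.
\end{lm}
\begin{proof}
Let $\oh'\supset\oh$ be the ring of series $\sum c_is^i$ over $\overline K$
with $v(c_i)\geq-(1+\epsilon)\fl{i/p}$. Then $y\in p^\epsilon\oh'$. Let
$\pi=p^{1/(p-1)}$, and let $I=(s^2,sy,\pi)\subset\oh'$. The ideal $I$ is
$s$-adically closed and contains $s^ay^b$ whenever $a+b\geq3$.

Moreover, $I$ is stable under the divided powers $f\mapsto f^n/n!$. It suffices
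to check the generators. For $\pi$ and $s^2$, use $v(n!)\leq(n-1)/(p-1)$. For
$sy$, only $n\geq p$ matters. Then $(sy)^n\in p^{\fl{n/p}+n\epsilon}\oh'$ and
$$\fl{n/p}+n\epsilon-v(n!)\geq n\epsilon-\frac n{p(p-1)}\geq\frac1{p-1}.$$
Hence $e^f\in1+I$ for every $f\in I$ without constant term.

By (\ref{sym}), $t_1\in I$ and $t_2\equiv s+cy \bmod I$. Therefore
$p^e\Phi_g'''\in\oh'$ by (\ref{phi}) and (\ref{Fg}), and
$$\omega x\equiv\omega s+\frac{(\omega s)^p}p\equiv
\sum_{j\geq0}\frac{(\omega s)^{p^j}}{p^j}\mod I .$$
The Artin--Hasse exponential is integral, so $Q\equiv\omega s\bmod I$. In
particular $Q\in(s,\pi)$, and thus $Q^p\in p^{1+\epsilon}\oh'$. The series
$Q^i/p^{(1+\epsilon)\fl{i/p}}$ then lie in $\oh'$. Their leading terms are unit
multiples of $s^i/p^{(1+\epsilon)\fl{i/p}}$. So every element of $\oh'$ is an
infinite integral combination of them. The $G_i$ lie in $K$, since $\Phi_g$ and
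$Q$ are defined over $K$.
\end{proof}

\begin{lm}\label{last}
Let $b_n=p^e\Phi_g^{(n+3)}(0)$. If $r\geq1$ and $n\geq(2r-1)p$, then
$$b_{n+(p-1)p^r}\equiv c^{p^r}b_n \mod p^r .$$
\end{lm}
\begin{proof}
Let $f[0,\ldots,i]$ denote the divided difference of a polynomial $f(w)$ at
$0,\ldots,i$. The $n^{th}$ derivative of $Q^i$ at $x=0$ is
$\omega^n\,i!\cdot w^n[0,\ldots,i]$. Hence
\begin{equation}\label{sum}
b_{n+(p-1)p^r}-c^{p^r}b_n=\omega^{n+(p-1)p^r}\sum_i i!\,G_i\,f[0,\ldots,i],
\end{equation}
where $f=w^n(w^{(p-1)p^r}-1)$. The sum is finite.

Consider the discs $v(w-a)\geq1/(2p)$ for $0\leq a<p$. On each of them,
$v(f)\geq r-\frac12$. For $a=0$, this follows from the bound on $n$. For
$a\neq0$, $v(w^{(p-1)p}-1)\geq\frac12$, and each further $p^{th}$ power adds
$1$.

Let $b=\fl{i/p}$ and $j=\fl{b/p}$. The divided difference is the sum of the
residues of $f/\prod_{l=0}^i(w-l)$. On each disc, at most $b+1$ of the factors
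$w-l$ are not units. Rescaling the discs to radius $1$ gives
$$v\big(f[0,\ldots,i]\big)\geq r-\frac12-\frac b{2p}>r-1-\frac j2 .$$

By Lemma \ref{mult}, $v(i!\,G_i)\geq v(b!)-\epsilon b$. As $p\geq7$, the right
side is at least $j-\frac7{18}(j+1)$. Valuations in $K$ are integers, so
$$v(i!\,G_i)\geq\Big\lceil\frac{11j-7}{18}\Big\rceil\geq\frac j2 .$$
Every term of (\ref{sum}) thus has valuation greater than $r-1$, and hence at
least $r$.
\end{proof}

For $n=3d-4+g$, $b_n=p^eN_{g,d}$. If $d\geq\frac23pr$, then $n\geq(2r-1)p$. By
Lemma \ref{hasse}, $c^{p^r}\equiv a_p^{3p^r}\bmod p^r$. The proof of Theorem
\ref{plane} is complete.

\subsection{The Prime $3$}
The equivalence of $3\mid N_d$ and $3\mid d$ is checked in [P] for $d\leq12$.
It holds for all $d$ for an elementary reason. By Lucas' theorem, Kontsevich's
recursion [K-M] reduces to
$$N_d\equiv d^2\sum_{i+j=d}\binom{d-2}{i-1}(iN_i)(jN_j)\mod3 .$$
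For $d=3m+2$, only the terms with $i\equiv j\equiv1$ remain. For $d=3m+4$, only
those with $i\equiv j\equiv2$ remain. Induction and a second application of
Lucas' theorem give
$$N_{3m}\equiv0,\qquad N_{3m+1}\equiv(-1)^m,\qquad N_{3m+2}\equiv1\mod3 .$$

\end{document}
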